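\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremintro*}{Theorem}
\newtheorem*{corintro*}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title[Almost anisotropic systems of quadratic forms]{Almost anisotropic systems of quadratic forms and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

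\begin{document}
\begin{abstract}
Let $q_1,\dots,q_r$ be very general complex quadratic forms in $n$ variables. For fixed $r$, the form $t_1q_1+\dots+t_rq_r$ over $\C(t_1,\dots,t_r)$ is hyperbolic up to a summand of bounded dimension. We prove that for $r\ge n^{1/2+\eps}$ it is almost anisotropic: its Witt index is at most $n^{1-\delta}$. More generally, in this range every $j$-dimensional subvariety of a very general intersection of $r$ hypersurfaces of degree $d$ in $\P^{n-1}$ has degree divisible by $d^{\lfloor j/n^{1-\delta}\rfloor}$. This yields smooth Fano complete intersections, also over $\Q$, on which the integral Hodge conjecture fails in almost every dimension below the middle.
\end{abstract}
\maketitle

\section*{Introduction}
The \textit{Witt index} $i_W(q)$ of a regular quadratic form $q$ is the largest dimension of a subspace on which $q$ vanishes. Over a function field it is usually studied through completions. For function fields of curves over complete discretely valued fields, the local-global principle of Harbater, Hartmann, and Krashen \cite{hhk09,hhk15} reduces isotropy to local questions, which Springer's theorem can answer. This gives the $u$-invariant of many such fields, and Cassady \cite{universal} used it to find the dimensions of their anisotropic universal forms.

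In higher transcendence degree the local-global principle fails \cite{as,cas23}. The computations of $u$-invariants by Tsen and Lang and by Leep \cite{leep} pass instead through systems of quadratic forms over the ground field. The basic link between the two subjects is the \textit{generic member}
\[
	q_t=t_1q_1+\dots+t_rq_r
\]
of a system $q_1,\dots,q_r$ in $n$ variables over $k$, viewed as a form over $k(t_1,\dots,t_r)$. For $r=2$, Amer \cite{amer} showed that $i_W(q_t)$ is the largest dimension of a subspace on which both forms vanish (see also \cite{brumer}). For $r<n$, Colliot-Th\'el\`ene and Levine \cite{cl} showed that $q_t$ is isotropic exactly when the system has a zero-cycle of degree one.

We study how large $i_W(q_t)$ must be when $k$ is algebraically closed. For $r\ge n$ it can be zero. For fixed $r$, the Tsen--Lang theorem gives $i_W(q_t)=n/2-O(1)$. When $r=o(n)$, the system has common zeros in every $(r+1)$-dimensional subspace of $k^n$, so one might expect a positive proportion of $q_t$ to be hyperbolic. We show that this is false.

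The question has a geometric meaning: $i_W(q_t)>j$ if and only if the intersection of the quadrics $q_i=0$ contains a $j$-dimensional subvariety of odd degree (Proposition \ref{witt and degree}). On a smooth complex complete intersection $X$, the integral Hodge conjecture for $j$-cycles, $2j<\dim X$, asserts that there is a $j$-cycle of degree one. Koll\'ar \cite{kollar} disproved this for very general hypersurfaces of suitable large degree, and his examples were developed further in \cite{totaro,paulsen}. These hypersurfaces are of general type. There are also unirational counterexamples to the conjecture \cite{cv,schreieder}, but we know of no published counterexample among Fano complete intersections. For these, degenerations to quadric bundles have been used to obstruct a decomposition of the diagonal \cite{lz,ottem}.

\textbf{Main results and structure.} Section \ref{background} fixes notation, and Section \ref{preliminaries} relates Witt indices, degrees of subvarieties, and specialization. The main construction is in Section \ref{construction}. We write down a short system of forms with integer coefficients that loses all its non-trivial zeros once few linear equations with transcendental coefficients are imposed.

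Section \ref{witt section} applies this system to quadratic forms.
\begin{theoremintro*}[\ref{witt theorem}]
For every $\eps>0$ there is a $\delta>0$ such that the following holds for all large $n$ and all $r\ge n^{1/2+\eps}$. Over every field $k$ of characteristic $\ne2$ there is a system of $r$ quadratic forms in $n$ variables whose generic member is regular and satisfies
\[
	i_W(t_1q_1+\dots+t_rq_r)\le n^{1-\delta}.
\]
If $k$ is uncountable and algebraically closed, every very general system has this property.
\end{theoremintro*}

In Section \ref{hodge section} we turn to complete intersections of arbitrary degree.
\begin{theoremintro*}[\ref{degree theorem}]
For every $d\ge2$ and $\eps>0$ there is a $\delta>0$ such that the following holds for all large $n$ and $n^{1/2+\eps}\le r<n$. On a very general complete intersection $X\subset\P^{n-1}_\C$ of $r$ hypersurfaces of degree $d$, every subvariety of dimension $j$ has degree divisible by $d^{\lfloor j/n^{1-\delta}\rfloor}$. The same is true for some smooth complete intersections of this type defined over $\Q$.
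\end{theoremintro*}

For $2j>\dim X$ the integral Hodge conjecture holds by the Lefschetz hyperplane theorem. Thus the next result is asymptotically the most extensive failure that a complete intersection can have.
\begin{corintro*}[\ref{almost all}]
For every $d\ge2$ there are smooth Fano complete intersections $X_n$ of hypersurfaces of degree $d$, defined over $\Q$ and with $\dim X_n\to\infty$, such that the integral Hodge conjecture for $j$-cycles on $X_n$ fails for all but $o(\dim X_n)$ of the integers $j$ with $0\le 2j<\dim X_n$.
\end{corintro*}

Several ingredients are classical. Bounding degrees by specialization is Koll\'ar's idea, and reduction modulo a prime is used in this way in \cite{totaro}. The relation between the integral Hodge conjecture and zero-cycles over function fields appears in \cite{cv}. The valuation argument for diagonal forms with monomial coefficients goes back to Springer. The new ingredient is the system of Section \ref{construction}. We do not determine the true order of growth of the Witt index (see Remark \ref{limits}), and we obtain no new values of the $u$- or $m$-invariant.

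\section{Background and Notation}
\label{background}
Whenever we speak of Witt indices, the characteristic is $\ne2$; otherwise it is arbitrary. We use two theorems of Springer. First, if $\varphi$ and $\psi$ are anisotropic over $K$, then $\varphi\perp s\psi$ is anisotropic over $K((s))$ \cite[Proposition~VI.1.9]{lam}. Second, an anisotropic quadratic form stays anisotropic over extensions of odd degree \cite[Theorem~VII.2.7]{lam}.

A \textit{system} of degree $d$ in $n$ variables is a tuple $F=(F_1,\dots,F_r)$ of forms of degree $d$, some of which may be zero. Its zero scheme is $Y(F)\subset\P^{n-1}$. A \textit{subvariety} is an integral closed subscheme. A system over an uncountable algebraically closed field is \textit{very general} if its coefficients are algebraically independent over the prime field. This excludes only countably many hypersurfaces in the space of systems.

We need two facts on valuations. The first is Chevalley's theorem \cite[Theorem~3.1.1]{ep}: if $R$ is a subring of a field $k$ and $\mathfrak p\subset R$ is a prime ideal, then some valuation ring of $k$ contains $R$ and has maximal ideal lying over $\mathfrak p$.

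The second concerns $E=k((s_1))\cdots((s_M))$. This field has a Henselian valuation $v$ with value group $\Z^M$ for which $v(s_1),\dots,v(s_M)$ is the standard basis. If $L/E$ is finite, then $v$ extends uniquely to $L$, with value group $\Gamma_L\subset\Q^M$, and
\begin{equation}
\label{ramification}
	[\Gamma_L:\Z^M]\ \text{ divides }\ [L:E].
\end{equation}
This follows by induction on $M$ from the formula $[L:E]=ef$ for finite extensions of complete discretely valued fields.

\section{Preliminaries}
\label{preliminaries}
Degrees of subvarieties can be detected on linear sections over a larger field, even when the intersection is not proper.
\begin{lemma}
\label{sections}
Let $Z\subset\P^{n-1}_k$ be a subvariety of dimension $j$, let $E/k$ be a field extension, and let $\Lambda\subset\P^{n-1}_E$ be defined by at most $j$ linear equations. Then $Z_E\cap\Lambda$ supports a zero-cycle of degree $\deg Z$.
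\end{lemma}
\begin{proof}
After adding zero equations, we may assume that $\Lambda$ is defined by $j$ sections of $\cO(1)$. Intersecting $[Z_E]$ with the corresponding pseudo-divisors \cite[Section~2.3]{fulton} gives a zero-cycle on $Z_E\cap\Lambda$ that represents $c_1(\cO(1))^j\cap[Z_E]$.
\end{proof}

For $j=0$ the next result is contained in \cite{cl}.
\begin{prop}
\label{witt and degree}
Let $k$ be algebraically closed of characteristic $\ne2$, and let $q=(q_1,\dots,q_r)$ be a system of quadratic forms over $k$ with regular generic member $q_t$. Then $i_W(q_t)>j$ if and only if $Y(q)$ contains a $j$-dimensional subvariety of odd degree.
\end{prop}
\begin{proof}
Regard $K=k(t_1,\dots,t_r)$ as the function field of $\P^r$. Suppose that $q_t$ vanishes on a subspace $W\subset K^n$ of dimension $j+1$. Let $T\subset\P^r\times\P^{n-1}$ be the closure of $\P(W)$, a subvariety of dimension $r+j$. Write $\tau$ and $H$ for the hyperplane classes of the two factors. The generic fiber of $T\to\P^r$ is a linear space, so $\deg(\tau^rH^j\cap[T])=1$.

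Let $\mathcal Q=\cO^{r+1}/\cO(-1,0)$ be the pullback of the universal quotient bundle on $\P^r$. The map $(0,q_1,\dots,q_r)\colon\cO^{r+1}\to\cO(0,2)$ kills $\cO(-1,0)$ along $T$, because $q_t$ vanishes on $W$. It therefore defines a section of the rank $r$ bundle $\mathcal Q^\vee\otimes\cO(0,2)$ on $T$, whose zero set is $T\cap(\P^r\times Y(q))$. By \cite[Proposition~14.1]{fulton}, this zero set supports a $j$-cycle $z$ representing
\[
	c_r\big(\mathcal Q^\vee\otimes\cO(0,2)\big)\cap[T]=\sum_{i=0}^r(-\tau)^{r-i}(2H)^i\cap[T].
\]
Hence $\deg(H^j\cap z)$ is odd. The pushforward of $z$ to $Y(q)$ is thus a $j$-cycle of odd degree, and one of its components has odd degree.

Conversely, suppose that $w=i_W(q_t)\le j$, and write $q_t\simeq\varphi\perp\sum_{i=1}^wx_iy_i$ with $\varphi$ anisotropic. Over $E=K((s_1))\cdots((s_w))$, the $w$ equations $y_i=s_ix_i$ cut out the subform $\varphi\perp\langle s_1,\dots,s_w\rangle$. By Springer's two theorems, its quadric has no zero-cycle of odd degree. By Lemma \ref{sections}, every $j$-dimensional subvariety of $Y(q)$ has even degree.
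\end{proof}

The property we will establish for our systems is the following.
\begin{defin}
Let $c\ge1$ be an integer. A system $F$ of degree $d$ over an algebraically closed field is \textit{$c$-divisible} if, for all $j$, every $j$-dimensional subvariety of $Y(F)$ has degree divisible by $d^{\lfloor j/c\rfloor}$. A system over $\Z$ is \textit{$c$-divisible} if it is so over every algebraically closed field.
\end{defin}
This property is preserved when we adjoin further forms of degree $d$ or set some variables equal to zero. It also lifts along valuations.

\begin{lemma}
\label{lifting}
Let $k$ be algebraically closed, and let $\cO$ be a valuation ring of $k$ with residue field $\kappa$. If a system $G$ with coefficients in $\cO$ has $c$-divisible reduction $\overline G$ over $\kappa$, then $G$ is $c$-divisible over $k$.
\end{lemma}
\begin{proof}
Note that $\kappa$ is algebraically closed. Let $Z\subset Y(G)$ be a $j$-dimensional subvariety with homogeneous ideal $I\subset k[x]$, and put $B=\cO[x]/(I\cap\cO[x])$. Each graded piece of $B$ is finitely generated and torsion-free over $\cO$, hence free. So $Z_0=\operatorname{Proj}(B\otimes\kappa)$ is a closed subscheme of $Y(\overline G)$ with the same Hilbert polynomial as $Z$. In particular, $\deg Z$ is an integral combination of the degrees of the $j$-dimensional irreducible components of $Z_0$.
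\end{proof}

\begin{cor}
\label{generizing}
Let $F$ be a $c$-divisible system over $\Z$. Let $G$ be a system of the same degree, with the same number of forms and variables. Then $G$ is $c$-divisible over $k$ in each of these cases:
\begin{enumerate}[label=(\alph*)]
	\item $k$ is uncountable and algebraically closed, and $G$ is very general;
	\item $k=\C$, and $G$ has integer coefficients congruent to those of $F$ modulo a prime $p$.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), let $R$ be the polynomial ring generated over the prime field by the coefficients of $G$, and let $\mathfrak p$ be generated by the coefficients of $G-F$. In (b), let $R=\Z$ and $\mathfrak p=(p)$. Chevalley's theorem gives a valuation ring of $k$ along which $G$ reduces to $F$, and Lemma \ref{lifting} applies.
\end{proof}

\section{A system of forms on multilinear polynomials}
\label{construction}
In this section we construct $c$-divisible systems in $n$ variables in which both $c$ and the number of forms are much smaller than $n$.

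The starting point is the second half of the proof of Proposition \ref{witt and degree}. Think of a pair of variables as the coefficients of a linear polynomial $f_\alpha(z)$. The quadratic form $\sum_\alpha f_\alpha'\cdot f_\alpha(0)$ becomes anisotropic once each $f_\alpha$ is required to vanish at its own transcendental point. This costs one linear equation for every two variables. We pass to multilinear polynomials in $m$ variables and require vanishing to order slightly less than $m/2$, which costs only an exponentially small proportion of the coefficients.

\begin{notation}
\label{notation}
Fix integers $d,b\ge2$ and $1\le h\le m$, and write $[m]=\{1,\dots,m\}$. For a commutative ring $R$, let $V(R)$ be the module of tuples $f=(f_\alpha)_{\alpha\in[b]^m}$, where each $f_\alpha\in R[z_1,\dots,z_m]$ has degree at most one in each variable. The coefficients of the $f_\alpha$ serve as coordinates on $V$.

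For $J\subset[m]$, put $J'=[m]\setminus J$ and $\partial_J=\prod_{i\in J}\partial/\partial z_i$. Let $f_\alpha|_{z_J=0}$ be the result of setting $z_i=0$ for all $i\in J$. For $\beta\in[b]^{J'}$, define
\[
	\Phi_{J,\beta}(f)=\sum_{\alpha\in[b]^m,\ \alpha|_{J'}=\beta}(\partial_Jf_\alpha)^{d-1}\cdot\big(f_\alpha|_{z_J=0}\big).
\]
This is a polynomial in the variables $z_i$ with $i\in J'$, of degree at most $d$ in each. Its $(d+1)^{|J'|}$ coefficients are forms of degree $d$ on $V$, defined over $\Z$. Let $\Phi$ be the system consisting of all coefficients of all $\Phi_{J,\beta}$ with $|J|\ge h$. It has $\rho$ forms in $N$ variables, where
\[
	N=(2b)^m,\qquad \rho=\sum_{i=h}^m\binom mi\big((d+1)b\big)^{m-i}.
\]

Given an array $s=(s_{i,u})_{i\in[m],\,u\in[b]}$ of elements of a field, put $p_\alpha=(s_{1,\alpha_1},\dots,s_{m,\alpha_m})$. Let $\Lambda(s)\subset\P^{N-1}$ be defined by the linear equations
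\[
	(\partial_If_\alpha)(p_\alpha)=0\qquad\text{for all }\alpha\in[b]^m\text{ and all }I\subset[m]\text{ with }|I|<h.
\]
The number of these equations is
\[
	c=b^m\sum_{i=0}^{h-1}\binom mi.
\]
The system $\Phi$ does not depend on $s$.
\end{notation}

\begin{example}
\label{small system}
Let $d=m=2$ and $h=1$. Then $\Phi$ has $6b+1$ quadratic forms in $4b^2$ variables, and $c=b^2$. If we write $f_\alpha=A_\alpha+B_\alpha z_1+C_\alpha z_2+D_\alpha z_1z_2$, the forms are $\sum_\alpha A_\alpha D_\alpha$ and the coefficients of the $2b$ quadratic polynomials
\[
	\sum_{\alpha_2=u}(B_\alpha+D_\alpha z_2)(A_\alpha+C_\alpha z_2),\qquad
	\sum_{\alpha_1=u}(C_\alpha+D_\alpha z_1)(A_\alpha+B_\alpha z_1)\qquad(u\in[b]).
\]
\end{example}

The key point is that every zero of $\Phi$ on $\Lambda(s)$ produces a zero of a diagonal form with distinct monomial coefficients.
\begin{lemma}
\label{diagonal}
Let $s$ be an array over a field $L$, and suppose that $Y(\Phi)\cap\Lambda(s)$ has an $L$-point. Then there are $J\subset[m]$, $\beta\in[b]^{J'}$, and elements $y_\alpha\in L$, indexed by the $\alpha$ with $\alpha|_{J'}=\beta$ and not all zero, such that
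\begin{equation}
\label{diagonal equation}
	\sum_{\alpha|_{J'}=\beta}\Big(\prod_{i\in J}s_{i,\alpha_i}\Big)\,y_\alpha^d=0.
\end{equation}
\end{lemma}
\begin{proof}
Represent the point by a non-zero $f\in V(L)$, and expand each $f_\alpha$ around $p_\alpha$:
\[
	f_\alpha=\sum_{I\subset[m]}y_{\alpha,I}\prod_{i\in I}(z_i-s_{i,\alpha_i}),\qquad y_{\alpha,I}=(\partial_If_\alpha)(p_\alpha).
\]
This expansion is valid in every characteristic, since $f_\alpha$ is multilinear. Among all pairs $(\alpha^0,J)$ with $y_{\alpha^0,J}\ne0$, choose one with $|J|$ minimal. The equations of $\Lambda(s)$ force $|J|\ge h$. Put $\beta=\alpha^0|_{J'}$ and $y_\alpha=y_{\alpha,J}$. Since $f$ is a zero of $\Phi$, the polynomial $\Phi_{J,\beta}(f)$ vanishes identically.

Now substitute $z_i=s_{i,\beta_i}$ for $i\in J'$. Let $\alpha$ satisfy $\alpha|_{J'}=\beta$. In the expansion of $f_\alpha$, the substitution kills the terms with $I\not\subset J$. The terms with $I\subsetneq J$ are zero by the minimality of $|J|$. So $f_\alpha$ becomes
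\[
	y_\alpha\prod_{i\in J}(z_i-s_{i,\alpha_i}).
\]
The substitution commutes with $\partial_J$ and with setting $z_J=0$. Hence $\partial_Jf_\alpha$ becomes $y_\alpha$, and $f_\alpha|_{z_J=0}$ becomes $(-1)^{|J|}y_\alpha\prod_{i\in J}s_{i,\alpha_i}$. Therefore $\Phi_{J,\beta}(f)=0$ gives \eqref{diagonal equation}, and $y_{\alpha^0}\ne0$.
\end{proof}

Because $\Phi$ does not involve $s$, we can apply Lemma \ref{diagonal} to several independent arrays at once.
\begin{prop}
\label{phi divisible}
In the situation of Notation \ref{notation}, the system $\Phi$ is $c$-divisible.
\end{prop}
\begin{proof}
Let $k$ be algebraically closed, let $Z\subset Y(\Phi)_k$ be a subvariety of dimension $j$, and put $a=\lfloor j/c\rfloor$. We may assume $a\ge1$. Take $a$ arrays $s^{(1)},\dots,s^{(a)}$ of independent variables, and let $E$ be the iterated Laurent series field over $k$ in all of them. Its value group is $\Gamma=\Gamma_1\oplus\dots\oplus\Gamma_a$, where $\Gamma_l$ has the elements $v(s^{(l)}_{i,u})$ as a basis. The linear space $\Lambda=\bigcap_l\Lambda(s^{(l)})$ is defined by $ac\le j$ equations over $E$. By Lemma \ref{sections}, it is enough to show that every closed point of $Y(\Phi)_E\cap\Lambda$ has degree divisible by $d^a$.

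Let $L$ be the residue field of such a point, and fix $l\in[a]$. Lemma \ref{diagonal} gives a non-trivial relation \eqref{diagonal equation} over $L$ with $s=s^{(l)}$. Two of its non-zero terms, with indices $\alpha\ne\alpha'$, must have the same valuation. Thus
\[
	\sigma_l=\sum_{i\in J}\Big(v\big(s^{(l)}_{i,\alpha_i}\big)-v\big(s^{(l)}_{i,\alpha'_i}\big)\Big)=d\cdot v(y_{\alpha'}/y_\alpha)
\]
lies in $\Gamma_l\cap d\,\Gamma_L$. The indices $\alpha$ and $\alpha'$ agree on $J'$, so they differ somewhere on $J$. Hence $\sigma_l$ has a coordinate equal to $1$.

The vectors $\sigma_1,\dots,\sigma_a$ lie in different summands of $\Gamma$. It follows that $\sigma_1/d,\dots,\sigma_a/d$ generate a subgroup of $\Gamma_L/\Gamma$ isomorphic to $(\Z/d\Z)^a$. By \eqref{ramification}, $d^a$ divides $[L:E]$.
\end{proof}

It remains to choose the parameters.
\begin{theorem}
\label{systems exist}
For every $d\ge2$ and $\eps>0$ there is a $\delta>0$ with the following property. For all large $n$ there is a system of degree $d$ over $\Z$, with fewer than $n^{1/2+\eps}$ forms in $n$ variables, that is $c$-divisible for some $c\le n^{1-\delta}$.
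\end{theorem}
\begin{proof}
We may assume $\eps\le1/2$. Put $\eta=\eps/4$, fix $b\ge2$ with $(2b)^\eta\ge2(d+1)$, and let $\delta=\eta^2/\log(2b)$. Given $n\ge2$, let $m$ be the least integer with $N=(2b)^m\ge n$, so that $N<2bn$. Take $h=\lceil(1/2-\eta)m\rceil$ in Notation \ref{notation}.

Hoeffding's inequality \cite{hoeffding} gives $\sum_{i\le(1/2-\eta)m}\binom mi\le2^me^{-2\eta^2m}$. Therefore
\[
	c\le Ne^{-2\eta^2m}=N^{1-2\delta}.
\]
Since $m-h\le(1/2+\eta)m$, we also have
\[
	\rho\le\big(2(d+1)\big)^m\,b^{(1/2+\eta)m}\le N^{1/2+2\eta}=N^{1/2+\eps/2}.
\]
As $b$ does not depend on $n$, we get $c\le n^{1-\delta}$ and $\rho<n^{1/2+\eps}$ for large $n$. By Proposition \ref{phi divisible}, setting $N-n$ of the variables of $\Phi$ equal to zero gives the required system.
\end{proof}

\section{Almost anisotropic forms over rational function fields}
\label{witt section}
We now take $d=2$ and bound the Witt index of the generic member. We then compare it with the Witt indices over completions.

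\begin{theorem}
\label{witt theorem}
For every $\eps>0$ there is a $\delta>0$ such that the following holds for all large $n$ and all $r\ge n^{1/2+\eps}$. Over every field $k$ of characteristic $\ne2$ there is a system of $r$ quadratic forms in $n$ variables whose generic member is regular and satisfies
\[
	i_W(t_1q_1+\dots+t_rq_r)\le n^{1-\delta}.
\]
If $k$ is uncountable and algebraically closed, every very general system has this property.
\end{theorem}
\begin{proof}
Take the system of Theorem \ref{systems exist} for $d=2$. It has fewer than $r$ forms, and we adjoin copies of $x_1^2+\dots+x_n^2$ until it has exactly $r$. The resulting system is $c$-divisible with $c\le n^{1-\delta}$. Its generic member is regular over $k(t_1,\dots,t_r)$, since one of its members is regular. Over $\overline k$, its zero scheme has no $c$-dimensional subvariety of odd degree. By Proposition \ref{witt and degree}, the Witt index is at most $c$ over $\overline k(t_1,\dots,t_r)$, and hence also over $k(t_1,\dots,t_r)$.

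A very general system has regular generic member and is $c$-divisible by Corollary \ref{generizing}(a), so the same argument applies to it.
\end{proof}

\begin{example}
\label{quarter}
Applying this argument to Example \ref{small system} shows that, for every $b\ge2$, a very general system of $6b+1$ quadratic forms in $4b^2$ variables has $i_W(q_t)\le b^2$.
\end{example}

The form $t_1^{-1}q_t$ is defined over $K=k(\P^{r-1})$, and has the same Witt index over $K$ as over the purely transcendental extension $K(t_1)$. For a closed point $P\in\P^{r-1}$, let $K_P$ be the fraction field of the complete local ring at $P$. These are the analogues of the fields attached to closed points in \cite{hhk15,universal}. They detect almost none of the anisotropy in Theorem \ref{witt theorem}.

\begin{prop}
\label{local}
Let $k$ be uncountable and algebraically closed of characteristic $\ne2$, and let $q$ be a very general system of $r\le n$ quadratic forms in $n$ variables. For every closed point $P\in\P^{r-1}$, the anisotropic part of $t_1^{-1}q_t$ over $K_P$ has dimension less than $\sqrt{2r}+1$.
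\end{prop}
\begin{proof}
Symmetric matrices of corank at least $\nu$ have codimension $\nu(\nu+1)/2$. As $P$ moves in a space of dimension $r-1$, a dimension count shows that the corank $\nu$ of the member at any $P$ satisfies $\nu(\nu+1)/2\le r-1$. So $\nu<\sqrt{2r}$. Over the complete local ring at $P$, a scalar multiple of the form therefore has a unimodular orthogonal summand of rank $n-\nu$. By Hensel's lemma all units of this ring are squares, so the summand has anisotropic part of dimension at most one.
\end{proof}

Thus for $n^{1/2+\eps}\le r\le n$ the anisotropic part has dimension $n-o(n)$ over $K$, but dimension $O(\sqrt n)$ over every $K_P$.

\begin{remark}
\label{limits}
Over an algebraically closed field, every system with regular generic member satisfies
\[
	i_W(q_t)\ge\max\left\{\frac{n-2^{r-1}}2,\ \left\lfloor\frac n{r+1}\right\rfloor\right\}.
\]
The first bound is the Tsen--Lang theorem for $k(\P^{r-1})$. For the second, suppose that all $q_i$ vanish on $W\subset k^n$. If $W^\perp$ is the intersection of the $r$ orthogonal complements, then $\dim W^\perp/W\ge n-(r+1)\dim W$, and $W$ can be enlarged as long as this exceeds $r$. So $r$ must grow with $n$ in Theorem \ref{witt theorem}, and $\delta\le1/2+\eps$. We do not know whether $i_W(q_t)=o(n)$ for very general systems with $r=\lceil n^\theta\rceil$ and $0<\theta\le1/2$.
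\end{remark}

\section{The integral Hodge conjecture for complete intersections}
\label{hodge section}
Finally, we apply Theorem \ref{systems exist} in arbitrary degree to smooth complex varieties.

\begin{theorem}
\label{degree theorem}
For every $d\ge2$ and $\eps>0$ there is a $\delta>0$ such that the following holds for all large $n$ and $n^{1/2+\eps}\le r<n$. On a very general complete intersection $X\subset\P^{n-1}_\C$ of $r$ hypersurfaces of degree $d$, every subvariety of dimension $j$ has degree divisible by $d^{\lfloor j/n^{1-\delta}\rfloor}$. The same is true for some smooth complete intersections of this type defined over $\Q$.
\end{theorem}
\begin{proof}
Adjoin zero forms to the system of Theorem \ref{systems exist} to obtain a $c$-divisible system $F$ of $r$ forms over $\Z$, with $c\le n^{1-\delta}$. Since $\lfloor j/c\rfloor\ge\lfloor j/n^{1-\delta}\rfloor$, the first claim follows from Corollary \ref{generizing}(a).

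For the second claim, fix a prime $p$. The integral systems congruent to $F$ modulo $p$ are Zariski dense in the space of all complex systems. So one of them defines a smooth complete intersection over $\Q$. By Corollary \ref{generizing}(b), the divisibility holds for all of its complex subvarieties.
\end{proof}

For a smooth projective complex variety $X$, let $Z_j(X)$ be the group of integral Hodge classes in $H^{2\dim X-2j}(X,\Z)$ modulo the classes of $j$-cycles. The integral Hodge conjecture for $j$-cycles asserts that $Z_j(X)=0$.

\begin{cor}
\label{defect}
Let $X$ be as in Theorem \ref{degree theorem}, and let $2j<\dim X$. Then $Z_j(X)$ is a finite cyclic group of order divisible by $d^{\lfloor j/n^{1-\delta}\rfloor}$.
\end{cor}
\begin{proof}
Poincar\'e duality and the Lefschetz hyperplane theorem give
\[
	H^{2\dim X-2j}(X,\Z)\cong H_{2j}(X,\Z)\cong H_{2j}(\P^{n-1},\Z)=\Z,
\]
and the class of a subvariety corresponds to its degree. This group is rationally spanned by the class of a linear section, so it consists of Hodge classes. Hence $Z_j(X)$ is cyclic, and its order is the greatest common divisor of the degrees of the $j$-dimensional subvarieties of $X$.
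\end{proof}

\begin{cor}
\label{almost all}
For every $d\ge2$ there are smooth Fano complete intersections $X_n$ of hypersurfaces of degree $d$, defined over $\Q$ and with $\dim X_n\to\infty$, such that the integral Hodge conjecture for $j$-cycles on $X_n$ fails for all but $o(\dim X_n)$ of the integers $j$ with $0\le 2j<\dim X_n$.
\end{cor}
\begin{proof}
Take $\eps=1/6$ and $r=\lceil n^{2/3}\rceil$ in Theorem \ref{degree theorem}. Then $\dim X_n=n-1-r\sim n$, and the canonical bundle $\cO(dr-n)$ is anti-ample for large $n$. By Corollary \ref{defect}, $Z_j(X_n)\ne0$ whenever $n^{1-\delta}\le j<\frac12\dim X_n$.
\end{proof}

\begin{example}
Take $b=4$ in Example \ref{quarter}. A very general intersection of $25$ quadrics in $\P^{63}$ is a Fano variety of dimension $38$ on which every subvariety of dimension at least $16$ has even degree. So the integral Hodge conjecture fails on it for cycles of dimensions $16$, $17$, and $18$.
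\end{example}

\end{document}
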